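\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\Zp}{\widehat{\Z}^{(p')}}
\newcommand{\lang}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\fib}{fib}
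\DeclareMathOperator{\im}{im}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\Rlim}{Rlim}

\title{Realization of tame homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\noindent
Every finite group is the fundamental group of a smooth projective variety (Serre \cite{Ser58}). It is natural to ask the same question for the higher homotopy groups. In characteristic $p>0$, the appropriate ones are the tame homotopy groups $\pi^t_n$ of H\"ubner and Schmidt \cite{HS21}. They agree with the \'etale homotopy groups for projective varieties, and they were introduced in part because the latter carry no higher information on affine varieties (Achinger \cite{Ach17}). Little seems to be known about which groups occur at the prime $p$.

The Godeaux--Serre construction and its descendants (Atiyah--Hirzebruch \cite{AH62}, Totaro \cite{Tot99}, Antieau--Bhatt--Mathew \cite{ABM21}) approximate classifying stacks of group schemes. They do not apply to a space such as $K(\Z/p\Z,n)$ for $n\ge 2$. Any finite complex can be imitated by a union of linear spaces (cf.\ Kapovich--Koll\'ar \cite{KK14}), but such varieties are reducible. Homotopy groups of spheres appear for Calabi--Yau varieties (see Mondal--Reinecke \cite{MR23} for the unipotent version). In this paper we show that, as far as finite $p$-groups are concerned, the higher homotopy of a smooth projective variety is subject to no restriction at all.

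\medskip
Let $k$ be an algebraically closed field of characteristic $p>0$. We write $\Pi^t(X)$ for the profinite tame homotopy type of a smooth $k$-variety $X$, and we put $\Zp=\prod_{\ell\ne p}\Z_\ell$. A space is \emph{$\pi$-finite} if it has finitely many components and finitely many nontrivial homotopy groups, all of them finite. A map is \emph{$d$-connected} if it is bijective on $\pi_i$ for $i<d$ and surjective on $\pi_d$.

\begin{theorem}[Realization]\label{realization}
Let $B$ be a connected $\pi$-finite space such that $\pi_i(B)$ is a $p$-group for all $i\ge2$. Then for every $d\ge2$ there exist a smooth projective $k$-variety $Y$ of dimension $d$ and a $d$-connected map
\[
\Pi^t(Y)\lang B\times K(\Zp,2).
\]
\end{theorem}

Thus one may prescribe an arbitrary finite fundamental group, arbitrary finite abelian $p$-groups in higher degrees, the action of the former on the latter, and all Postnikov invariants. The factor $K(\Zp,2)$ accounts for the hyperplane class and is invisible at $p$.

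\medskip
We deduce this from a relative statement. Galois theory realizes every finite covering space of $\Pi^t(X)$ by a finite morphism $Y\to X$. We show that the same holds, below the dimension, if the fibre is allowed to have higher homotopy. We call a fibration with $\pi$-finite fibre $F$ a \emph{higher $p$-covering} if $\pi_i(F,x)$ is a $p$-group for all $i\ge1$ and all $x\in F$.

\begin{theorem}[Higher coverings]\label{covering}
Let $X$ be a smooth projective $k$-variety of dimension $d\ge2$ and let $E\to\Pi^t(X)$ be a higher $p$-covering with $E$ connected. Then there exist a smooth projective variety $Y$, a finite flat morphism $Y\to X$ and a $d$-connected map
\[
\Pi^t(Y)\lang E
\]
over $\Pi^t(X)$. The morphism $Y\to X$ can be chosen \'etale over any given finite set of points of $X$.
\end{theorem}

Among the consequences are the following.
\begin{enumerate}
\item (Annihilation of cohomology) Every smooth projective variety $X$ has a finite cover by a \emph{smooth} variety $Y$ such that $H^i(X,\cO_X)\to H^i(Y,\cO_Y)$ is zero for all $i>0$. Without smoothness this is known by work of Hochster--Huneke \cite{HH92} and Bhatt \cite{Bha12a}.
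\item (Highly connected covers) A simply connected smooth projective variety $X$ of dimension $d\ge2$ has a smooth finite cover $Y$ with $H^i(Y,\F_p)=0$ for $0<i<d$ if and only if $H^i(X,\Q_p)=0$ for $0<i<d$.
\item (Affine varieties) Assuming resolution of singularities, the homotopy types $\Pi^t(Y)$ of Theorem~\ref{realization} are also tame homotopy types of smooth affine varieties.
\end{enumerate}
Resolution is used in (3) only. The connectivity in both theorems is best possible, because $H^{d+1}(Y,\F_p)=0$. Our results do not solve the whole realization problem: we do not determine which infinite higher homotopy groups occur, and the method says nothing about higher torsion prime to $p$.

\medskip
By a Postnikov induction, it suffices to prove Theorem~\ref{covering} for the fibre $K(A,n)$, with $A$ an $\F_p$-vector space. Such a fibration is given by a class in $H^{n+1}(X,A)$. It is well known that this class can be killed by solving Artin--Schreier equations for a \v Cech cochain. This is the ``equational lemma'' of \cite{HH92} and Huneke--Lyubeznik \cite{HL07}; see also Bhatt \cite{Bha12b}. For $n=1$, smooth covers killing the class are provided by Kresch--Vistoli \cite{KV04}. Our task is to kill the class while controlling the entire homotopy type of the cover.

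To this end we view the solutions of the equations as complete intersections in a smooth, non-proper variety $W$. This variety is the zeroth term of a simplicial scheme $W_\bullet$ representing the fibration. The main observation is that one and the same smooth projective variety $Y$ is a complete intersection in \emph{every} term $W_r$. A Lefschetz theorem, proved in Section~\ref{sec:lef} by Grothendieck's method \cite{SGA2}, then shows that $Y\to W_\bullet$ is $d$-connected term by term.

\section{Review of profinite homotopy types}

All schemes are of finite type over $k$, and varieties are integral. A profinite space is a pro-object in the $\infty$-category of $\pi$-finite spaces. For a scheme or a simplicial scheme $X$, we denote by $\Pi(X)$ its profinite \'etale homotopy type. We will use the following standard facts, for which we refer to \cite{AM69}, \cite{Fri82}, \cite{Hoy18} and \cite[Appendix E]{Lur}.

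\begin{enumerate}
\item[(H1)] Finite covering spaces of $\Pi(X)$ correspond to finite \'etale covers of $X$ (cartesian ones, if $X$ is simplicial). The cohomology of $\Pi(X)$ with finite local coefficients is \'etale cohomology.
\item[(H2)] Let $d\ge2$. A map $S\to T$ of connected profinite spaces is $d$-connected if and only if it is an isomorphism on $\pi_1$ and $H^j(T,S;M)=0$ for all $j\le d$ and all local systems $M$ of finite abelian groups on $T$.
\item[(H3)] Let $A$ be a local system of finite abelian groups on $X$ and $n\ge1$. Fibrations over $\Pi(X)$ with fibre an Eilenberg--MacLane space in degree $n$ and band $A$ are classified by $H^{n+1}(X,A)$. Suppose that the sheaf of spaces defined by a simplicial $X$-scheme $W_\bullet$ on the big \'etale site is weakly equivalent to the $K(A,n)$-torsor with class $\alpha$. Then $\Pi(W_\bullet)\to\Pi(X)$ is the fibration with class $\alpha$.
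\end{enumerate}

Here $H^j(T,S;M)$ is relative cohomology. Its vanishing for $j\le d$ means that $H^j(T,M)\to H^j(S,M)$ is bijective for $j<d$ and injective for $j=d$. The class of $d$-connected maps is stable under composition and under homotopy pullback. Moreover, $d$-connectedness can be checked after pullback to a surjective finite covering space of the target.

\medskip
For a smooth variety $X$, let $\Pi^t(X)$ be the profinite completion of the Artin--Mazur homotopy type of the tame site $(X/k)_t$. Its homotopy groups are the groups $\pi_n^t(X/k)$ of \cite[\S5]{HS21}. Indeed, tame hypercoverings are \'etale hypercoverings, so the homotopy groups are profinite before completion by \cite[\S11]{AM69}.

\begin{lemma}\label{tame=etale}
If $X$ is smooth and projective, then $\Pi(X)\to\Pi^t(X)$ is an equivalence.
\end{lemma}

\begin{proof}
As $X$ is proper, all its finite \'etale covers are tame. Tame and \'etale cohomology with locally constant coefficients agree by \cite[Proposition 8.2]{HS21}. Now apply (H2).
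\end{proof}

We will therefore work with $\Pi(X)$ and \'etale cohomology until the end of Section~\ref{sec:appl}.

\section{A Lefschetz theorem}\label{sec:lef}

In this section $X$ is a smooth projective variety of dimension $d\ge2$, and $L$ is an ample, globally generated line bundle on $X$. We identify a vector bundle with the $X$-scheme representing its sections. We write $L$ also for its pullback to any $X$-scheme.

\begin{definition}
A vector bundle on $X$ is \emph{positive} if it has the form $V=L^{m_1}\oplus\dots\oplus L^{m_e}$ with all $m_i\ge1$. An \emph{envelope} is a finite, flat, surjective morphism $f:W\to V$ such that
\begin{enumerate}
\item[(a)] $V$ is positive and $W$ is a smooth variety,
\item[(b)] $f_*\cO_W$ has a finite filtration whose graded pieces are pullbacks of vector bundles on $X$.
\end{enumerate}
The \emph{core} of $f$ is the scheme-theoretic preimage $Y\subset W$ of the zero section.
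\end{definition}

The core is finite and flat over $X$, and $\dim W=d+e$. The following remark is what makes this notion useful for us.

\begin{remark}\label{stabilize}
If $f:W\to V$ is an envelope and $V'$ is positive, then $W\times_XV'\to V\oplus V'$ is an envelope with the same core.
\end{remark}

The goal of this section is the following result.

\begin{theorem}\label{lefschetz}
Let $f:W\to V$ be an envelope with core $Y$.
\begin{enumerate}
\item[(i)] Restriction is an equivalence from finite \'etale covers of $W$ to finite \'etale covers of $Y$.
\item[(ii)] If $M$ is a local system of finite abelian groups of order prime to $p$ on $W$, then $H^j(W,Y;M)=0$ for $j\le d$.
\item[(iii)] The same holds if $M$ is the pullback of an $\F_p$-local system on $X$.
\end{enumerate}
\end{theorem}

We first prove three lemmas on the formal completion $\widehat W$ of $W$ along $Y$. Let $t_i\in H^0(W,L^{m_i})$ be the components of $f$, and let $I$ be the ideal sheaf of $Y$. Since $f$ is flat, the $t_i$ locally form a regular sequence generating $I$. We will repeatedly use that, by Serre vanishing and duality, every vector bundle $\cF$ on $X$ satisfies
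\begin{equation}\label{serre}
H^j(X,\cF\otimes L^{-m})=0\qquad\text{for } j<d \text{ and } m\gg0.
\end{equation}

\begin{lemma}\label{formal}
Let $\cF$ be a vector bundle on $X$ and $\cF_W$ its pullback to $W$. Then the complex
\[
Q(\cF)=\fib\Big(R\Gamma(W,\cF_W)\lang \Rlim_r R\Gamma(W,\cF_W/I^r\cF_W)\Big)
\]
has no cohomology in degrees $\le d$. In particular, $H^0(W,L^m)=H^0(\widehat W,L^m)$ for all $m\in\Z$.
\end{lemma}

\begin{proof}
We push forward to $V$. The graded pieces of the filtration in (b) are locally free, so the filtration remains exact modulo any power of the ideal of the zero section. This reduces us to the case $W=V$. Then the map on $H^j$ is the inclusion
\[
\bigoplus_{r\ge0}H^j(X,\cF\otimes\Sym^rV^\vee)\lang\prod_{r\ge0}H^j(X,\cF\otimes\Sym^rV^\vee).
\]
It is always injective. As $\Sym^rV^\vee$ is a sum of bundles $L^{-m}$ with $m\ge r$, it is bijective for $j<d$ by \eqref{serre}.
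\end{proof}

\begin{lemma}\label{generation}
Let $\cE$ be a vector bundle on $\widehat W$. Then $\cE\otimes L^m$ is generated by finitely many global sections for $m\gg0$.
\end{lemma}

\begin{proof}
We write $H^j_*(-)=\bigoplus_{m\in\Z}H^j(-\otimes L^m)$. The direct image of $\cE/I\cE$ on $X$ is a vector bundle. Since $d\ge2$, Serre vanishing and \eqref{serre} show that $H^1_*(\cE/I\cE)$ is finite-dimensional. Hence
\[
\bigoplus_{r\ge0}H^1_*(I^r\cE/I^{r+1}\cE)=H^1_*(\cE/I\cE)\otimes_kk[t_1,\dots,t_e]
\]
is a noetherian $k[t_1,\dots,t_e]$-module. The connecting homomorphisms
\[
\beta_r:H^0_*(\cE/I^r\cE)\lang H^1_*(I^r\cE/I^{r+1}\cE)
\]
satisfy $\beta_{r+1}(t_ig)=t_i\beta_r(g)$. So $\bigoplus_r\im\beta_r$ is a submodule, and there is an integer $c\ge1$ such that
\[
\im\beta_r=\sum_{|a|=r-c}t^a\im\beta_c\qquad\text{for all }r\ge c .
\]
Let $r>c$ and $g\in H^0(\cE/I^r\cE\otimes L^m)$. We find $g_a\in H^0_*(\cE/I^c\cE)$ of the appropriate twists with $\beta_r(g)=\beta_r(\sum t^ag_a)$. Thus $g$ lifts to $\cE/I^{r+1}\cE\otimes L^m$ after a modification by a section divisible by $I^{r-c}$. Starting with $r=c+1$ and iterating, we obtain an $I$-adically convergent sequence. Therefore every section of $\cE/I^{c+1}\cE\otimes L^m$ is congruent modulo $I$ to a section of $\cE\otimes L^m$.

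The subscheme defined by $I^{c+1}$ is finite over $X$. Hence $\cE/I^{c+1}\cE\otimes L^m$ is generated by finitely many global sections for $m\gg0$, and we conclude by Nakayama's lemma.
\end{proof}

\begin{lemma}\label{algebraize}
\begin{enumerate}
\item[(i)] Every vector bundle on $\widehat W$ is the completion of a vector bundle on an open neighbourhood of $Y$ in $W$.
\item[(ii)] If $\cF$ is a vector bundle on an open neighbourhood $U$ of $Y$, then $H^0(U,\cF)=H^0(\widehat W,\widehat\cF)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Applying Lemma~\ref{generation} twice, we write the given bundle as the cokernel of a map between finite sums of powers of $L$. By Lemma~\ref{formal}, this map is defined on $W$. Its cokernel on $W$ is coherent with locally free completion, hence locally free near $Y$.

(ii) The map is injective because $U$ is integral. Since $W$ is affine over $X$, the bundle $L$ is ample on $U$. Dualizing a presentation of $\cF^\vee$, we obtain an exact sequence $0\to\cF\to\cF_0\to\cF_1$ on $U$, where $\cF_0$ and $\cF_1$ are finite sums of powers of $L$. By Lemma~\ref{formal}, a section of $\widehat\cF$ comes from a section of $\cF_0$. The image of the latter in $\cF_1$ vanishes on $\widehat W$, hence on $U$.
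\end{proof}

\begin{proof}[Proof of Theorem~\ref{lefschetz}]
We may assume $e>0$. Put $S=\bigoplus_{m\ge0}H^0(X,L^m)$ and $\overline V=\Proj S[t_1,\dots,t_e]$ with $\deg t_i=m_i$. Then $V$ is the open subset of $\overline V$ on which $S_+$ does not vanish. The common zero locus of the $t_i$ in $\overline V$ is the zero section of $V$. Let $\overline W$ be the normalization of $\overline V$ in the function field of $W$, and let $u:W\hookrightarrow\overline W$ be the inclusion. We record:
\begin{enumerate}
\item[$(*)$] $\overline W$ is a projective variety of dimension $d+e$, and $Y$ is set-theoretically the intersection of $e$ ample divisors on $\overline W$.
\end{enumerate}

(i) The normalization of $\overline W$ in a connected finite \'etale cover $W'\to W$ also has property $(*)$, with $Y\times_WW'$ in place of $Y$. By Grothendieck's connectedness theorem \cite[XIII, \S2]{SGA2}, the intersection of $e$ ample divisors on a projective variety of dimension $>e$ is nonempty and connected. Hence $Y\times_WW'$ is connected, and restriction is fully faithful.

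A finite \'etale cover of $Y$ extends uniquely to $\widehat W$, where it is given by a vector bundle with an algebra structure. By Lemma~\ref{algebraize}, the bundle, its multiplication and its unit extend to an open neighbourhood $U$ of $Y$, and the algebra axioms hold there. After shrinking $U$, we obtain a finite \'etale cover of $U$. The closure of $W\smallsetminus U$ in $\overline W$ does not meet $Y$, so it has dimension $<e$ by $(*)$. Hence $W\smallsetminus U$ has codimension $>d$ in the smooth variety $W$. By purity of the branch locus, the cover extends to $W$.

\smallskip
(ii) Put $O=\overline W\smallsetminus Y$ and $N=d+e$. Since $Y$ is closed in $\overline W$ and contained in $W$, we have
\[
H^j(W,Y;M)=H^j_c(O,Ru_*M).
\]
By Verdier duality and the smoothness of $W$, this group is dual to
\[
H^{2N-j}(O,u_!M^\vee(N)).
\]
By $(*)$, $O$ is a union of $e$ affine open subsets. Artin vanishing and Mayer--Vietoris show that its cohomological dimension is at most $N+e-1$. For $j\le d$ we have $2N-j\ge N+e$, so the group vanishes.

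\smallskip
(iii) Let $\cM=M\otimes_{\F_p}\cO_X$, a vector bundle on $X$ with a Frobenius-linear endomorphism $F$. On every $X$-scheme we have the Artin--Schreier sequence
\[
0\lang M\lang\cM\xrightarrow{\ F-1\ }\cM\lang0 .
\]
We apply this to $W$ and to the infinitesimal neighbourhoods of $Y$, all of which have the same \'etale cohomology as $Y$. Passing to the limit gives
\[
R\Gamma(W,Y;M)=\fib\big(F-1:Q(\cM)\to Q(\cM)\big),
\]
and the assertion follows from Lemma~\ref{formal}.
\end{proof}

\section{The envelope of a cohomology class}\label{sec:env}

Let $X$ be a smooth projective variety of dimension $d\ge2$. We fix an $\F_p$-local system $A$ on $X$, an integer $n\ge1$ and a class $\alpha\in H^{n+1}(X,A)$. In this section we associate with these data a smooth finite cover $Y\to X$.

\medskip
Put $\cA=A\otimes_{\F_p}\cO_X$. If $F$ denotes the absolute Frobenius of $X$, then $F^*\cA=\cA$ canonically. For any vector bundle $\cE$ we also write $F:\cE\to F^*\cE$ for the homomorphism of $X$-group schemes which raises local coordinates to the $p$-th power.

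Choose a very ample line bundle $L$ and divisors $D_0,\dots,D_h\in|L|$, $h>n$, with empty intersection. For $J\subset\{0,\dots,h\}$ put $D_J=\sum_{j\in J}D_j$. For $N\ge1$ and $i\ge0$ let
\[
C^i(N)=\bigoplus_{|J|=i+1}\cA(ND_J),
\]
and put $C^{-1}(N)=0$. The \v Cech differential $\delta$ gives the Koszul resolution
\[
0\lang\cA\lang C^0(N)\stackrel{\delta}{\lang}C^1(N)\stackrel{\delta}{\lang}\cdots .
\]
It is split exact on each $X\smallsetminus D_j$. So it is exact on the big \'etale site, and the kernels $Z^i(N)\subset C^i(N)$ of $\delta$ are vector bundles. We have $F^*C^i(N)=C^i(pN)$ and $F^*Z^i(N)=Z^i(pN)$.

Let $\iota:C^\bullet(N)\to C^\bullet(pN)$ be the linear map given by the inclusions of sheaves. Then
\[
\wp=F-\iota:\ C^\bullet(N)\lang C^\bullet(pN)
\]
is a map of complexes of group schemes extending $F-1:\cA\to\cA$. We consider its fibre $K^\bullet(N)$, given by
\[
K^i(N)=C^i(N)\oplus C^{i-1}(pN),\qquad\partial(v,c)=(\delta v,\ \wp v-\delta c).
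\]
By the Artin--Schreier sequence, $K^\bullet(N)$ is a resolution of $A$ on the big \'etale site of $X$. Its terms are vector bundles, but its differentials are only additive.

\begin{lemma}\label{cocycle}
For all sufficiently large $N$, the class $\alpha$ is represented by a cocycle in $\Gamma(X,K^{n+1}(N))$.
\end{lemma}

\begin{proof}
On the small \'etale site, $\colim_NK^\bullet(N)$ is a resolution of $A$. Its terms are sums of direct images of quasi-coherent sheaves on the affine open subsets $X\smallsetminus D_J$, $J\neq\varnothing$, and hence are acyclic. Global sections commute with the colimit.
\end{proof}

Replacing $L$ by $L^N$ and $D_j$ by $ND_j$ for large $N$, we may assume the following, where $K^\bullet=K^\bullet(1)$.
\begin{enumerate}
\item[(L1)] $\alpha$ is represented by a cocycle $(a,b)\in\Gamma(X,K^{n+1})$. Thus $\delta a=0$ and $\wp a=\delta b$.
\item[(L2)] For all $m\ge1$, the bundle $\cA^\vee\otimes\cA\otimes L^m$ is globally generated, and the global sections of $\cA\otimes L^m$ generate its $1$-jets at every closed point.
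\end{enumerate}
We define
\[
T=\delta^{-1}(a)\subset C^n(1),\qquad W=\partial^{-1}(a,b)\subset K^n .
\]
The scheme $T$ is a torsor under $Z^n(1)$. For a point $v$ of $T$ we have $\delta(\wp v-b)=0$. Since $n\ge1$, the map $\delta:C^{n-1}(p)\to Z^n(p)$ is surjective, and so $W\to T$ is a torsor under $Z^{n-1}(p)$. In particular, $W$ is a smooth variety, smooth and surjective over $X$.

Put $V=C^{n-1}(p^2)$. For $\phi=(\phi_0,\phi_1)$ in the finite-dimensional vector space $H^0(X,V)\oplus\Hom_{\cO_X}(K^n,V)$, we consider the $X$-morphism
\[
f_\phi:W\lang V,\qquad(v,c)\longmapsto Fc-\phi_0-\phi_1(v,c).
\]
Let $Y_\phi\subset W$ be the preimage of the zero section.

\begin{proposition}\label{envelope}
\begin{enumerate}
\item[(i)] For every $\phi$, the morphism $f_\phi$ is finite, flat and surjective. Moreover, $f_{\phi*}\cO_W$ has a finite filtration whose graded pieces are pullbacks of vector bundles on $X$.
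\item[(ii)] For general $\phi$, the scheme $Y_\phi$ is smooth, and $Y_\phi\to X$ is \'etale over a given finite set of points of $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The scheme $P=T\times_XC^{n-1}(p)$ is a torsor under the vector bundle $\cE=Z^n(1)\oplus C^{n-1}(p)$, and $F^*\cE=Z^n(p)\oplus V$. Consider
\[
\Phi:P\lang F^*\cE,\qquad(v,c)\longmapsto\big(\wp v-\delta c-b,\ Fc-\phi_0-\phi_1(v,c)\big).
\]
Its base change along $0\oplus V\hookrightarrow F^*\cE$ is $f_\phi$. So it suffices to prove the assertions for $\Phi$.

Locally on $X$, choose a section of $P$ and a basis of $\cE$. We obtain coordinates $x_1,\dots,x_s$ on $P$ and $y_1,\dots,y_s$ on $F^*\cE$, in which $\Phi$ is given by
\[
y_i=x_i^p+\lambda_i(x_1,\dots,x_s),\qquad\deg\lambda_i\le1 .
\]
Hence $\Phi_*\cO_P$ is locally free, with basis the monomials $x^\nu$, $0\le\nu_i<p$. As $P$ is a torsor under a vector bundle, the notion of a function of degree $\le r$ on $P$ does not depend on the coordinates. Let $\mathcal B_r\subset\Phi_*\cO_P$ be the submodule generated by these functions. Substituting $y_i-\lambda_i$ for $x_i^p$ lowers the degree in $x$, so $\mathcal B_r$ has as a basis the above monomials with $|\nu|\le r$. Therefore $\mathcal B_r/\mathcal B_{r-1}$ is the pullback of the degree $r$ part of $\Sym\cE^\vee$ modulo the $p$-th powers of linear forms. This is a vector bundle on $X$.

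\smallskip
(ii) Let $e$ be the rank of $V$, so that $\dim W=d+e$ by (i). We regard $f_\phi$ as a section of the pullback of $V$ to $W$. By (L2), the sections $\phi_0+\phi_1$ realize every $1$-jet at every closed point of the total space $K^n$. Indeed, one first chooses $\phi_1$ to obtain the desired derivative along the fibre, and then $\phi_0$ to correct the value and the remaining derivatives. The same then holds on the closed subvariety $W\subset K^n$.

Thus, for a closed point $w\in W$, the $1$-jet of $f_\phi$ at $w$ is a surjective affine-linear function of $\phi$. The jets with value zero and with derivative of rank $<e$ form a subset of codimension $e+(d+1)>\dim W$. So for general $\phi$ no such jet occurs anywhere on $W$, and $Y_\phi$ is smooth.

For the last assertion we may assume that the given points are closed. At every point of $P$ over $x\in X(k)$, the differential of $\Phi$ along the fibre is the linear map
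\[
\cE(x)\lang Z^n(p)(x)\oplus V(x),\qquad(v,c)\longmapsto-\big(\iota v+\delta c,\ \phi_1(v,c)\big).
\]
Source and target have the same dimension. The first component is surjective, and the second can be prescribed arbitrarily by (L2). Hence the map is bijective for general $\phi_1$, and then $Y_\phi=\Phi^{-1}(0)$ is \'etale over $x$.
\end{proof}

\begin{remark}
Let $A=\F_p$, $(a,b)=0$ and $\phi=0$. Then the reduced scheme $(Y_\phi)_{\mathrm{red}}$ is the union of the sections of $Z^n(1)$ given by the $\F_p$-valued $n$-cocycles on the simplex $\Delta^h$. These cocycles are the $h$-simplices of the standard simplicial model of $K(\F_p,n)$. So in this case our varieties are smoothings of a thickening of a union of copies of $X$, glued according to the combinatorics of $K(\F_p,n)$. We will not use this description.
\end{remark}

\section{The homotopy type of the core}

We keep the notation of Section~\ref{sec:env}. Let $Y=Y_\phi$, and let $E_\alpha\to\Pi(X)$ be the fibration with class $\alpha$ as in (H3).

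\begin{theorem}\label{core}
The scheme $Y$ is connected, and there is a $d$-connected map $\Pi(Y)\to E_\alpha$ over $\Pi(X)$.
\end{theorem}

We first construct a suitable presentation of $E_\alpha$.

\begin{lemma}\label{simplicial}
There is a simplicial $X$-scheme $W_\bullet$ with the following properties.
\begin{enumerate}
\item[(i)] $W_r=W\times_XV_r$, where $V_r$ is a finite sum of bundles $\cA\otimes L^m$ with $m\ge1$.
\item[(ii)] The zero sections $W\to W_r$ define a morphism from the constant simplicial scheme $W$ to $W_\bullet$.
\item[(iii)] $\Pi(W_\bullet)\simeq E_\alpha$ over $\Pi(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H=\ker(\partial:K^n\to K^{n+1})$. Then $W$ is an $H$-torsor for the \'etale topology. We place the complex of commutative $X$-group schemes
\[
\tau_{\le n}K^\bullet=\big[K^0\to K^1\to\dots\to K^{n-1}\to H\big]
\]
in homological degrees $n,\dots,0$. Let $\Gamma_\bullet$ be the simplicial group scheme associated with it by the Dold--Kan correspondence. Explicitly,
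\[
\Gamma_r=H\oplus V_r,\qquad V_r=\bigoplus_{j=1}^n\ \bigoplus_{[r]\twoheadrightarrow[j]}K^{n-j},
\]
and $H$ is a constant simplicial subgroup of $\Gamma_\bullet$. The contracted product
\[
W_\bullet=W\times^H\Gamma_\bullet
\]
has properties (i) and (ii).

Since $A\to\tau_{\le n}K^\bullet$ is a quasi-isomorphism on the big \'etale site, the map $K(A,n)\to\Gamma_\bullet$ is a weak equivalence of simplicial sheaves of abelian groups. Hence the $\Gamma_\bullet$-torsor $W_\bullet$ defines a $K(A,n)$-torsor. Its class is the image of $[W]$ under
\[
H^1(X,H)\lang H^{n+1}(X,\tau_{\le n}K^\bullet)=H^{n+1}(X,A).
\]
As $W$ is the torsor of primitives of the cocycle $(a,b)$, this image is $\pm\alpha$. The sign does not affect the fibration, since it can be absorbed by the automorphism $-1$ of $A$. So (iii) follows from (H3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{core}]
The composite $Y\hookrightarrow W\to W_\bullet$ induces a map $\Pi(Y)\to E_\alpha$ over $\Pi(X)$. We may check our assertions after base change to a connected finite \'etale cover of $X$, and we choose one which trivializes $A$. The pullback of $L$ is ample and globally generated, and the bundles $V$ and $V_r$ become positive. By Proposition~\ref{envelope}\,(i) and Remark~\ref{stabilize},
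\[
W_r\lang V\oplus V_r
\]
is then an envelope with core $Y$ for every $r\ge0$.

By Theorem~\ref{lefschetz}\,(i), each inclusion $Y\hookrightarrow W_r$ induces an equivalence on finite \'etale covers. Hence cartesian finite \'etale covers of $W_\bullet$ are equivalent to those of the constant simplicial scheme $Y$, that is, to finite \'etale covers of $Y$. As $E_\alpha$ is connected, it follows that $Y$ is connected and that $\pi_1(Y)\to\pi_1(E_\alpha)$ is an isomorphism.

By (H2), it remains to show that $H^j(W_\bullet,Y;M)=0$ for $j\le d$ and every finite $\pi_1(E_\alpha)$-module $M$. We may assume that $M$ is simple. The homomorphism $\pi_1(E_\alpha)\to\pi_1(X)$ is surjective. Its kernel is a finite $p$-group, trivial if $n\ge2$, and a normal $p$-subgroup acts trivially on every simple module killed by $p$. Hence either $M$ has order prime to $p$, or it comes from an $\F_p$-local system on $X$. In both cases, Theorem~\ref{lefschetz} shows that the terms of the spectral sequence
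\[
E_1^{r,j}=H^j(W_r,Y;M)\Longrightarrow H^{r+j}(W_\bullet,Y;M)
\]
vanish for $j\le d$. Since $r\ge0$, the abutment vanishes in degrees $\le d$.
\end{proof}

\section{Proof of the main theorems}

By Lemma~\ref{tame=etale}, we may write $\Pi$ for $\Pi^t$ in both statements.

\begin{proof}[Proof of Theorem~\ref{covering}]
We factor $E\to\Pi(X)$ by its Moore--Postnikov tower, and we refine each stage by the Frattini series of the relevant homotopy group. This is possible because the terms of the series are characteristic subgroups. We obtain a finite tower
\[
E=E_s\lang E_{s-1}\lang\cdots\lang E_0\lang\Pi(X).
\]
Here $E_0$ is a connected finite covering space, and $E_{i+1}\to E_i$ has fibre $K(A_i,n_i)$, with $n_i\ge1$ and $A_i$ a finite $\F_p$-vector space.

We construct inductively smooth projective varieties $Y_i$, finite and flat over $X$ and \'etale over the given finite set, together with $d$-connected maps $\Pi(Y_i)\to E_i$ over $\Pi(X)$. For $Y_0$ we take the finite \'etale cover corresponding to $E_0$. Given $Y_i$, put
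\[
E'=E_{i+1}\times_{E_i}\Pi(Y_i).
\]
Then $E'\to E_{i+1}$ is $d$-connected. By (H3), the fibration $E'\to\Pi(Y_i)$ is given by a class in $H^{n_i+1}(Y_i,A_i)$, where $A_i$ is now viewed as a local system. Proposition~\ref{envelope} and Theorem~\ref{core} provide a smooth projective variety $Y_{i+1}$, finite and flat over $Y_i$ and \'etale over the preimage of the given finite set, with a $d$-connected map $\Pi(Y_{i+1})\to E'$. The composite $\Pi(Y_{i+1})\to E_{i+1}$ is $d$-connected. Finally, we put $Y=Y_s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{realization}]
Let $G=\pi_1(B)$. By \cite[\S20]{Ser58}, there is a linear representation of $G$ whose projective space contains a $G$-stable smooth complete intersection $\widetilde X$ of dimension $d$ on which $G$ acts freely. Put $X=\widetilde X/G$. The bundle $\cO(1)$ descends to $X$. After trivializing the Tate twist, its Chern class and the cover $\widetilde X\to X$ define a map
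\[
g:\Pi(X)\lang BG\times K(\Zp,2).
\]

We claim that $g$ is $d$-connected. It suffices to check this for $\Pi(\widetilde X)\to K(\Zp,2)$. Both spaces are simply connected. For the coefficients $\F_\ell$, $\ell\ne p$, the condition in (H2) is the weak Lefschetz theorem. For $\F_p$ it holds because $K(\Zp,2)$ is $\F_p$-acyclic, while $H^j(\widetilde X,\cO)$, and hence $H^j(\widetilde X,\F_p)$, vanishes for $0<j<d$.

By assumption, $B\times K(\Zp,2)\to BG\times K(\Zp,2)$ is a higher $p$-covering with connected fibre. Let $E\to\Pi(X)$ be its pullback along $g$. Then $E\to B\times K(\Zp,2)$ is $d$-connected, and we conclude by applying Theorem~\ref{covering} to $E$.
\end{proof}

\section{Applications}\label{sec:appl}

\begin{example}
Let $B$ be a simply connected CW complex whose reduced integral homology is a finite $p$-group in each degree. Its homotopy groups are finite $p$-groups, so Theorem~\ref{realization} applies to its $d$-th Postnikov section. We obtain a simply connected smooth projective variety $Y$ of dimension $d$ with
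\[
H^i(Y,\Z/p^r\Z)\cong H^i(B,\Z/p^r\Z)\qquad\text{for all }i<d,\ r\ge1,
\]
compatibly with all cohomology operations in this range. For $\ell\ne p$, the $\Z_\ell$-cohomology of $Y$ in degrees $<d$ is that of projective space. For $B=K(\Z/p\Z,n)$, $2\le n<d$, we get a class in $H^n(Y,\F_p)$ which generates a free unstable algebra over the Steenrod algebra in degrees $<d$.
\end{example}

In the following, a \emph{finite cover} is a finite surjective morphism of varieties. Recall that, for projective $X$, the space $H^i(X,\cO_X)$ is the direct sum of $H^i(X,\F_p)\otimes k$ and a subspace on which Frobenius is nilpotent.

\begin{corollary}[Annihilation of cohomology]
Every smooth projective variety $X$ has a finite cover $Y\to X$ with $Y$ smooth such that $H^i(X,\cO_X)\to H^i(Y,\cO_Y)$ is zero for all $i>0$.
\end{corollary}

\begin{proof}
The group $\bigoplus_{i>0}H^i(X,\F_p)$ is finite. A class of degree $1$ dies on a finite \'etale cover. A class of degree $n+1\ge2$ can be nonzero only if $\dim X\ge2$. It dies on the associated fibration with fibre $K(\F_p,n)$, hence on a smooth finite cover by Theorem~\ref{covering}. After finitely many steps we obtain a smooth finite cover $Y'\to X$ on which all these classes vanish. The image of $H^i(X,\cO_X)$ in $H^i(Y',\cO_{Y'})$ is then killed by a power $F^r$ of Frobenius for all $i>0$. We let $Y\to Y'$ be the $r$-th power of the absolute Frobenius, and we give $Y$ the induced $k$-structure. Since $k$ is perfect, $Y$ is smooth.
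\end{proof}

Bhatt \cite{Bha14} used rational $p$-adic cohomology as an obstruction to the existence of finite covers without intermediate coherent cohomology. For the Frobenius-semisimple part and simply connected varieties, there is no further obstruction.

\begin{corollary}[Highly connected covers]
For a simply connected smooth projective variety $X$ of dimension $d\ge2$, the following are equivalent.
\begin{enumerate}
\item[(i)] $H^i(X,\Q_p)=0$ for $0<i<d$.
\item[(ii)] There is a finite cover $Y\to X$ with $Y$ smooth and $H^i(Y,\F_p)=0$ for $0<i<d$.
\end{enumerate}
\end{corollary}

\begin{proof}
(ii)$\Rightarrow$(i): We have $H^i(Y,\Q_p)=0$ for $0<i<d$, and $H^i(X,\Q_p)$ injects into this group by the trace map.

(i)$\Rightarrow$(ii): Assume that $H^i(X,\F_p)=0$ for $0<i<n$, where $2\le n<d$. This holds for $n=2$. The group $A=H_n(\Pi(X),\Z_p)$ is a finitely generated $\Z_p$-module, and it is finite by (i). A simply connected profinite space is the product of its $\ell$-completions. By the Hurewicz theorem, the first homotopy group of the $p$-completion of $\Pi(X)$ which can be nontrivial is $\pi_n=A$.

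Let $E$ be the homotopy fibre of the canonical map $\Pi(X)\to K(A,n)$. It is simply connected, and $H^i(E,\F_p)=0$ for $0<i\le n$. The map $E\to\Pi(X)$ is a higher $p$-covering with fibre $K(A,n-1)$. This fibre is $\Q_p$-acyclic, so $H^*(E,\Q_p)=H^*(X,\Q_p)$. Theorem~\ref{covering} now yields a smooth finite cover $X'\to X$ which is simply connected, satisfies (i), and has $H^i(X',\F_p)=0$ for $0<i\le n$. We conclude by induction on $n$.
\end{proof}

Finally, we turn to affine varieties. Here we rely on the homotopy invariance theorem \cite[Theorem 15.4]{HS21}. It states that $H^i_t(U/k,M)\cong H^i_t(\A^1_U/k,M)$ for smooth $U$ and locally constant torsion sheaves $M$, provided that resolution of singularities holds over $k$ in the sense of \cite[Definition 15.1]{HS21}. See \cite{PS26} for recent announcements concerning resolution. We keep it as a hypothesis.

\begin{corollary}[Affine varieties]
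Assume that resolution of singularities holds over $k$, and let $B$ and $d$ be as in Theorem~\ref{realization}. Then there exist a smooth affine variety $U$ and a $d$-connected map $\Pi^t(U)\to B\times K(\Zp,2)$.
\end{corollary}

\begin{proof}
Let $Y$ be as in Theorem~\ref{realization}. By Jouanolou \cite{Jou73}, there is a torsor $U\to Y$ under a vector bundle with $U$ affine. We show that $\Pi^t(U)\to\Pi^t(Y)$ is an equivalence.

Since $U\to Y$ is smooth with geometrically connected fibres, connected covers of $Y$ remain connected over $U$. Let $U'\to U$ be a connected tame Galois cover. Its restriction to the geometric generic fibre of $U\to Y$ is a tame cover of an affine space, hence trivial. Therefore $k(U')=K'\cdot k(U)$ for a finite extension $K'/k(Y)$. If $Y'$ is the normalization of $Y$ in $K'$, then $U'=U\times_YY'$, and $Y'\to Y$ is \'etale by faithfully flat descent. So the map is an isomorphism on $\pi_1$.

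Zariski locally on $Y$, the morphism $U\to Y$ is an affine space. Homotopy invariance and Zariski descent show that it induces isomorphisms on tame cohomology with finite local coefficients. Now apply (H2).
\end{proof}

By \cite{Ach17}, all higher \'etale homotopy groups of $U$ vanish. Thus, granting resolution, passing from the \'etale to the tame site of an affine variety can produce any prescribed finite sequence of finite abelian $p$-groups as the $p$-parts of its first higher homotopy groups.

\begin{thebibliography}{ABM21}

\bibitem[Ach17]{Ach17} P.~Achinger, \emph{Wild ramification and $K(\pi,1)$ spaces}, Invent. Math. 210 (2017).

\bibitem[ABM21]{ABM21} B.~Antieau, B.~Bhatt and A.~Mathew, \emph{Counterexamples to Hochschild--Kostant--Rosenberg in characteristic $p$}, Forum Math. Sigma 9 (2021).

\bibitem[AM69]{AM69} M.~Artin and B.~Mazur, \emph{Etale homotopy}, Lecture Notes in Math. 100, Springer, 1969.

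\bibitem[AH62]{AH62} M.~F.~Atiyah and F.~Hirzebruch, \emph{Analytic cycles on complex manifolds}, Topology 1 (1962).

\bibitem[Bha12a]{Bha12a} B.~Bhatt, \emph{Derived splinters in positive characteristic}, Compos. Math. 148 (2012).

\bibitem[Bha12b]{Bha12b} B.~Bhatt, \emph{Annihilating the cohomology of group schemes}, Algebra Number Theory 6 (2012).

\bibitem[Bha14]{Bha14} B.~Bhatt, \emph{On the non-existence of small Cohen--Macaulay algebras}, J. Algebra 411 (2014).

\bibitem[Fri82]{Fri82} E.~M.~Friedlander, \emph{\'Etale homotopy of simplicial schemes}, Ann. of Math. Stud. 104, Princeton University Press, 1982.

\bibitem[HH92]{HH92} M.~Hochster and C.~Huneke, \emph{Infinite integral extensions and big Cohen--Macaulay algebras}, Ann. of Math. 135 (1992).

\bibitem[Hoy18]{Hoy18} M.~Hoyois, \emph{Higher Galois theory}, J. Pure Appl. Algebra 222 (2018).

\bibitem[HS21]{HS21} K.~H\"ubner and A.~Schmidt, \emph{The tame site of a scheme}, Invent. Math. 223 (2021); arXiv:2004.05468.

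\bibitem[HL07]{HL07} C.~Huneke and G.~Lyubeznik, \emph{Absolute integral closure in positive characteristic}, Adv. Math. 210 (2007).

\bibitem[Jou73]{Jou73} J.-P.~Jouanolou, \emph{Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique}, in: Algebraic $K$-theory I, Lecture Notes in Math. 341, Springer, 1973.

\bibitem[KK14]{KK14} M.~Kapovich and J.~Koll\'ar, \emph{Fundamental groups of links of isolated singularities}, J. Amer. Math. Soc. 27 (2014).

\bibitem[KV04]{KV04} A.~Kresch and A.~Vistoli, \emph{On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. 36 (2004).

\bibitem[Lur]{Lur} J.~Lurie, \emph{Spectral algebraic geometry}, book draft, 2018.

\bibitem[MR23]{MR23} S.~Mondal and E.~Reinecke, \emph{Unipotent homotopy theory of schemes}, preprint, 2023.

\bibitem[PS26]{PS26} A.~Perry and S.~Schreieder, \emph{Resolution of singularities in large characteristic}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

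\bibitem[Ser58]{Ser58} J.-P.~Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, in: Symposium internacional de topolog\'ia algebraica, Mexico, 1958.

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[Tot99]{Tot99} B.~Totaro, \emph{The Chow ring of a classifying space}, in: Algebraic $K$-theory, Proc. Sympos. Pure Math. 67, Amer. Math. Soc., 1999.

\end{thebibliography}
\end{document}
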